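# Lehmer's problem at CM points and non-vanishing of central values in all weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all vanishing Taylor coefficients of $\Delta$, $\eta$ and $\eta^3$ at all CM points. For $\Delta$ this proves the CM analogue of Lehmer's conjecture, proposed by O'Sullivan and Risager and previously known at nine points. For an arbitrary modular form of positive weight, we prove that no Taylor coefficient vanishes at any CM point of sufficiently large discriminant. We also prove non-vanishing of central values of canonical Hecke characters of odd discriminant, with no inequality required between the weight and the discriminant.

## 1. Introduction

Let $f$ have weight $k$. Put $y=\operatorname{Im}\tau$, $\mathcal D=q\,d/dq$ and $\partial=\mathcal D-k/(4\pi y)$. The operator $\partial$ raises the weight by $2$, and its iterates give the Taylor expansion of $f$ at $\tau$:
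$$(1-w)^{-k}f\Big(\frac{\tau-\bar\tau w}{1-w}\Big)=\sum_{n\ge0}\partial^nf(\tau)\frac{(-4\pi yw)^n}{n!}.$$

Amdeberhan, Ono and Singh [AOS] expressed Ramanujan's series $U_{2n}=8^n\mathcal D^n\eta^3/\eta^3$ and $V_{2n}=24^n\mathcal D^n\eta/\eta$ as explicit polynomials in Eisenstein series. Replacing $E_2$ by $E_2^*=E_2-3/(\pi y)$ in these polynomials replaces $\mathcal D$ by $\partial$. At CM points the resulting values are algebraic up to a period, and such derivatives of theta functions govern central $L$-values [RZ]. We ask when they vanish.

### Previous results

O'Sullivan and Risager [OR] proved that $\Delta$ has no non-trivially vanishing Taylor coefficient at the principal CM points of discriminants
$$-3,\ -4,\ -7,\ -8,\ -11,\ -15,\ -19,\ -20,\ -24.$$
They proposed that the same holds at every CM point, in analogy with Lehmer's conjecture at the cusp. Their method needs a separate computation for each point. Congruences for Taylor coefficients are studied in [LS, GMR]. Non-vanishing theorems in which the field varies, such as [BT], keep the infinity type fixed.

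For the $L$-values, let $N>3$ be squarefree with $N\equiv3\pmod 4$. Let $\mathrm{Cl}$ be the class group of $\mathbb Q(\sqrt{-N})$ and $h$ its order. Let $\Psi_k$ be the set of the $h$ *canonical* Hecke characters, defined by
$$\psi((\alpha))=\epsilon(\alpha)\alpha^{2k-1},$$
where $\epsilon$ is the Jacobi symbol modulo $\sqrt{-N}$. The central point is $s=k$ and the root number is $(-1)^{k-1}\left(\frac2N\right)$. For root number $+1$, non-vanishing results are known:

- for $k=1$ [MR];
- for fixed $N$ and large $k$ [Gr];
- for fixed $k$ and large $N$ [Y, KMY] (see also the moment formulas in [LY]).

The widest explicit range I know is due to Boxer and Diao [BD]: $N$ prime and $N\ge6.5(k-1)^2$.

### New results

Discriminants need not be fundamental.

**Theorem 1.** *Let $f\in\{\Delta,\eta,\eta^3\}$, let $\tau$ be a CM point of discriminant $D$, and let $n\ge0$. Then $\partial^nf(\tau)=0$ if and only if one of the following holds:*

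- *(a) $D=-4$ and $n$ is odd;*
- *(b) $D=-3$ and $3\nmid n$;*
- *(c) $f=\eta^3$, $D=-27$ and $n\equiv2\pmod3$.*

**Theorem 2.** *Let $f\ne0$ be a holomorphic modular form of positive integral or half-integral weight on a congruence subgroup. There is a constant $C_f$ such that $\partial^nf(\tau)\neq0$ for every $n\ge0$ and every CM point $\tau$ whose discriminant satisfies $|D|>C_f$.*

The constant $C_f$ is independent of $n$. It is ineffective, because the proof uses Siegel's theorem.

**Theorem 3.** *For every $N$ as above and every $k\ge1$ with root number $+1$,*
$$\sum_{\psi\in\Psi_k}L(\psi,k)>0,\qquad \#\{\psi\in\Psi_k:L(\psi,k)\ne0\}\ge\frac{h}{\#\mathrm{Cl}[2k-1]}.$$
*In particular, if $\gcd(2k-1,h)=1$, then $L(\psi,k)=0$ if and only if the root number is $-1$.*

**Corollary 4.** *Let $f$ be a newform of even weight $k$ on $\Gamma_0(M)$. For all but finitely many imaginary quadratic fields $K$ in which the primes dividing $M$ split, the following holds. For every $m\ge k/2$ there is an unramified Hecke character $\chi$ of $K$ with $\chi((\alpha))=(\alpha/\bar\alpha)^m$ and $L(\frac12,f\times\chi)\ne0$. For $f=\Delta$ this holds for every $K\neq\mathbb Q(i),\mathbb Q(\sqrt{-3})$.*

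The main idea is to use a prime that *ramifies* in the CM field. There the CM value of $E_2^*$ has a denominator. This denominator is large enough that the highest power of $E_2^*$ dominates $\partial^nf$ for all $n$ at once. Hecke operators and split primes handle the remaining cases. We prove nothing about Lehmer's conjecture at the cusp.

## 2. Formal identities

Write $P=E_2^*$, $Q=E_4$, $R=E_6$. Ramanujan's equations [Z, §5] read
$$\partial P=\frac{P^2-Q}{12},\qquad\partial Q=\frac{PQ-R}{3},\qquad\partial R=\frac{PR-Q^2}{2}.$$

Let $\mathcal M$ be a graded $\mathbb Q$-algebra of meromorphic forms that contains $Q,R$ and is stable under the Serre derivative $g\mapsto\partial g-\mathrm{wt}(g)Pg/12$. Regard $P$ as an indeterminate over $\mathcal M$. Suppose that $k>0$ and $\partial f=(kP/12+u)f$, with $u\in\mathcal M$ of weight $2$. Then $\partial^nf=F_nf$, where $F_n=F_n(P)\in\mathcal M[P]$ has weight $2n$ and
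$$F_0=1,\qquad F_{n+1}=\partial F_n+(kP/12+u)F_n.\tag{2.1}$$

Write $(k)_n=k(k+1)\cdots(k+n-1)$. The next identity is standard; compare [RZ] and [Z, §5].

**Lemma 2.1.** *We have*
$$F_n(P_0+12s)=(k)_n\,s^n\sum_{m=0}^n\binom nm\frac{F_m(P_0)}{(k)_m\,s^m}.$$

*Proof.* Let $L=12\,d/dP$. The derivation $[L,\partial]$ multiplies each homogeneous element by its weight, as one checks on $P$ and on $\mathcal M$. By (2.1) and induction, $LF_n=n(k+n-1)F_{n-1}$. Now apply Taylor's formula. ∎

The analogous standard formula for a holomorphic function $g$, given weight $k$, is
$$\frac{\partial^ng}{n!\,(k)_n}=\sum_{m=0}^n\frac{(-4\pi y)^{m-n}}{(n-m)!}\,\frac{\mathcal D^mg}{m!\,(k)_m}.\tag{2.2}$$

**Powers of $\eta$.** For $f=\Delta,\eta,\eta^3$ we have $u=0$, so $F_n\in\mathbb Z[\frac16][P,Q,R]$. Define $B_4,B_6$ by
$$Q=P^2-24B_4,\qquad R=P^3-36PB_4+216B_6.$$
Ramanujan's equations become
$$\partial P=2B_4,\qquad\partial B_4=3B_6,\qquad\partial B_6=PB_6-B_4^2.\tag{2.3}$$
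Hence also $F_n\in\mathbb Z[k/12][P,B_4,B_6]$.

**Theta constants.** For $\theta_2=2\eta(2\tau)^2/\eta(\tau)$ we have $u=e/24$, where $e=4E_2(2\tau)-2E_2(\tau)$. The three $\mathrm{SL}_2(\mathbb Z)$-conjugates of $e$ belong to $\theta_2,\theta_3,\theta_4$ and have constant terms $2,-1,-1$. So they are the roots of $e^3-3Qe-2R=0$. Differentiating gives $\partial e=(Pe+2Q-e^2)/6$. Thus $F_n\in\mathbb Z[\frac16][P,Q,R,e]$ for each theta constant.

For $a,b\in\mathbb Z$ put
$$\Theta_{a,b}(z;\tau)=e^{\pi z^2/(2y)}\sum_{n\in\mathbb Z+a/2}e^{\pi in^2\tau+2\pi in(z+b/2)}.$$

**Lemma 2.2.** *With $t=\lfloor m/2\rfloor$,*
$$\Theta_{a,b}(z;\tau)=\zeta\sum_{m\ge0,\ m\equiv ab\ (2)}2^t\,\partial^tg(\tau)\,\frac{(2\pi iz)^m}{m!}.$$
*Here $\zeta^4=1$, and $g=\eta^3$ if $ab$ is odd, while $g\in\{\theta_2,\theta_3,\theta_4\}$ otherwise.*

*Proof.* Without the factor $e^{\pi z^2/(2y)}$, the formula holds with $\mathcal D$ in place of $\partial$, by Jacobi's series for $\eta^3$. If $g$ has weight $k$, then $m!=4^t\,t!\,(k)_t$. Apply (2.2). ∎

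## 3. The value of $E_2^*$ at a CM point

Write $D=dc^2$, where $d$ is the discriminant of the CM field $K$. Let $\mathcal O$ be the order of discriminant $D$ and $h(D)$ its class number.

Regard $P,Q,R$ as homogeneous functions of lattices. The curve $\mathbb C/\Lambda$ is
$$E:\ Y^2=X^3-\frac Q{48}X+\frac R{864},\qquad\omega=\frac{dX}{2Y}.$$
For $\Lambda=\mathbb Z+\mathbb Z\tau$, Legendre's relation shows that $(X-P/12)\,dz$ has periods $1/(4\pi y)$ and $\bar\tau/(4\pi y)$. It is therefore cohomologous to a multiple of $d\bar z$. So in the CM case, $P$ is the unique number for which $(X-P/12)\omega$ is an eigenvector of $\mathcal O$ in $H^1_{\rm dR}(E)$; compare [K2].

It follows that $P$ is algebraic when $Q,R$ are, and that its formation commutes with Galois conjugation. The singular moduli of discriminant $D$ are all conjugate, so we obtain the following.

**Lemma 3.1.** *A weighted homogeneous polynomial over $\mathbb Q$ in $P,Q,R$ that vanishes at one CM point of discriminant $D$ vanishes at all of them.*

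In this situation we say that the polynomial *vanishes on $D$*.

Fix a prime $p$ and a valuation $v$ of $\overline{\mathbb Q}$ with $v(p)=1$ and maximal ideal $\mathfrak m$. CM curves have potentially good reduction. We may therefore scale $\Lambda$ so that $(E,\omega)$ has a $v$-integral Weierstrass model with unit discriminant. Denote its coordinates by $x,y$ and its usual coefficients by $a_i,b_i,c_i$. Then $X=x+b_2/12$, $Q=c_4$ and $R=-c_6$. For $p\ge5$ we take $b_2=0$.

The classes $\omega,x\omega$ form a basis of integral de Rham cohomology [K1, Appendix 1]. The eigenvector above is
$$(x-s)\omega,\qquad\text{where } P=b_2+12s.$$

**Lemma 3.2 (ramified primes).** *If $p$ is odd and $p\,\|\,D$, then $v(s)=-\frac12$. If $p=2$ and $8\,\|\,D$, then $v(s)=-\frac32$ and $v(b_2)\ge1$.*

*Proof.* Let $\varpi=\sqrt D$ in the first case and $\varpi=\sqrt D/2$ in the second. This is an endomorphism of trace zero whose degree is exactly divisible by $p$. It acts by
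$$\varpi^*\omega=\varpi\omega,\qquad\varpi^*(x\omega)=-\varpi\,x\omega+\beta\omega,$$
with $\beta$ integral. The eigenvector condition gives $s=\beta/(2\varpi)$.

Suppose $\beta\in\mathfrak m$. Then $\varpi^*$ is zero on $H^1_{\rm dR}(\bar E)=H^1_{\rm cris}(\bar E)/p$. Its determinant on $H^1_{\rm cris}(\bar E)$ is then divisible by $p^2$. But this determinant is $\deg\varpi$, a contradiction. Hence $v(s)=-v(2\varpi)$.

The formal logarithm is $t+a_1t^2/2+\cdots$, so
$$[\varpi](t)=\varpi t+\tfrac12a_1(\varpi-\varpi^2)t^2+\cdots.$$
This series is integral. For $p=2$ this forces $v(a_1)\ge\frac12$, and $b_2=a_1^2+4a_2$. ∎

For example, at $D=-7$ one has $P=3/\sqrt7$ when $\Delta=-1$.

**Lemma 3.3 (split primes, after Katz).** *Suppose that $p$ splits in $K$. It may divide $c$.*

- *(a) If $p\ge5$, then $P=\mathcal P(Q,R)$. Here $\mathcal P$ is a fixed element of weight $2$ in the $p$-adic completion of $\mathbb Z_{(p)}[Q,R,1/(\Delta E_{p-1})]$, and $\mathcal P\equiv E_{p+1}/E_{p-1}\pmod p$.*
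- *(b) If $p=3$, then $P$ is a unit, $B_4\in\mathfrak m$, and $B_6$ is integral.*

*Proof.* The reduction is ordinary. The unit root line [K1, Appendix 2] is an integral complement to $\omega$ and is stable under endomorphisms. It is therefore spanned by $(x-s)\omega$, and $s$ is integral.

By the same appendix, the unit root line is spanned by $(X-\mathcal P/12)\omega$, where $\mathcal P$ is the $p$-adic modular form with expansion $E_2(q)$. The congruences $E_{p-1}\equiv1$ and $E_{p+1}\equiv E_2$ give (a).

For (b), choose a model $y^2=g(x)=x^3+a_2x^2+a_4x+a_6$ with $s=0$. Then $(P,B_4,B_6)=(4a_2,2a_4,4a_6)$, and $a_2$ reduces to the Hasse invariant. The unit root line reduces to the image of Frobenius, whose classes are generically exact. In characteristic $3$, the form $x\,dx/y=xg(x)\,dx/y^3$ is exact only if the coefficient $a_4$ of $x^2$ in $xg(x)$ vanishes. ∎

## 4. Non-vanishing from a ramified prime

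**Proposition 4.1.** *Let $\tau$ have discriminant $D$. Then $\partial^nf(\tau)\ne0$ for all $n$ in each of these cases:*

1. *$f\in\{\eta,\eta^3,\theta_2,\theta_3,\theta_4\}$ and $p\,\|\,D$ for a prime $p\ge5$;*
2. *$f=\Delta$ and $p\,\|\,D$ for a prime $p\ge5$ with $p\ne13$;*
3. *$f=\Delta$ and $8\,\|\,D$.*

*Proof.* These forms have no zeros in the upper half-plane. By Lemma 2.1 with $P_0=b_2$, it suffices to prove
$$v(F_m(b_2))-v((k)_m)-m\,v(s)>0\qquad(m\ge1).\tag{4.1}$$
Indeed, $F_n(P)$ is then $(k)_ns^n$ times a unit. By §2, each $F_m(b_2)$ is integral. We use $v(r!)\le(r-1)/(p-1)$ for $r\ge1$.

First let $p\ge5$, so that $b_2=0$ and $v(s)=-\frac12$.

- For $k=\frac12$, we have $v((k)_m)\le v((2m-1)!)\le(m-1)/2$.
- For $k=\frac32$, we have $v((k)_m)=v((2m+1)!)-v(m!)$. This is less than $m/2$ if $p>5$ or $m\ge5$. For $p=5$ and $m=1,2,3,4$ it equals $0,1,1,1$, so only $m=2$ remains. Here $F_2(0)=-kQ/144$. We have $v(Q)>0$, because $Q$ is the Hasse invariant modulo $5$ and the reduction is supersingular.
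- For $k=12$, we have $F_1(0)=0$, and $(12)_2=12\cdot13$ is a unit. For $m\ge3$,
$$v((12)_m)\le\frac{m+10}{p-1}-v(11!)<\frac m2.$$

Now let $p=2$ and $k=12$. For $m=1,2,3,4$ we have $v((12)_m)=2,2,3,3$, and in general $v((12)_m)\le m+2$. So $v((12)_m)<3m/2$ for $m\ge2$. For $m=1$, use $F_1(b_2)=b_2$ and $v(b_2)\ge1$. ∎

## 5. Proof of Theorem 1

### 5.1. The listed coefficients vanish

We have $P=R=0$ at $i$, and $P=Q=0$ at $\rho=e^{2\pi i/3}$. So (a) and (b) follow from the weight of $F_n$.

For (c), put $\Theta=\Theta_{1,1}$. Comparing periods and zeros gives
$$\Theta(3z;3\tau)=C(\tau)\,\Theta(z;\tau)^3\big(\wp(z)-\wp(1/3)\big).$$
At $\tau=\rho$ we have $\Theta\in z\,\mathbb C[[z^6]]$, by (b) and Lemma 2.2, and $\wp\in z^{-2}\mathbb C[[z^6]]$. So the right side contains no power $z^m$ with $m\equiv5\pmod6$. Since $3\rho$ has discriminant $-27$, Lemma 2.2 gives (c).

### 5.2. Removing a ramified prime from the conductor

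**Lemma 5.1.** *Let $p\mid d$ and $D=D_0p^{2r}$, where the conductor of $D_0$ is prime to $p$. Let $f=\Delta$, or let $f\in\{\eta,\eta^3\}$ and $p\ge5$. If $F_n$ vanishes on $D$, then it vanishes on $D_0$.*

*Proof.* Say that a lattice has level $i$ if its discriminant is $D_0p^{2i}$. A lattice $\Lambda$ of level $i$ has $p$ sublattices of index $p$ and level $i+1$, which we call its children. It has one further sublattice of index $p$. For $i=0$ this is $\mathfrak p\Lambda$, of level $0$, where $\mathfrak p^2=(p)$. For $i\geq1$ it has level $i-1$, and it equals $p\Lambda'$ if $\Lambda$ is a child of $\Lambda'$.

For $f=\eta,\eta^3$, the theta series of Euler and Jacobi give
$$\sum_{a=0}^{p-1}f\Big(\frac{\tau+24a}p\Big)=\pm p^{k+1/2}f(p\tau).$$
Apply $\partial^n$. Any sublattice of index $p$ becomes $\mathbb Z+\mathbb Zp\tau$ after a change of basis and scaling. So if $F_n$ vanishes on $p$ of the $p+1$ sublattices, it vanishes on the last. Thus vanishing at level $r\ge1$ implies vanishing at level $\max(r-2,0)$.

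For $f=\Delta$, let $\Phi=\partial^n\Delta$, a lattice function of weight $w=12+2n$. Let $a_p$ be the coefficient of $q^p$ in $\Delta$. Applying $\partial^n$ to the Hecke relation gives
$$\sum_{[\Lambda:\Lambda']=p}\Phi(\Lambda')=a\,\Phi(\Lambda),\qquad a=a_p\,p^{-11-n}.$$
For $\Lambda$ of level $0$, let $S_i$ be the sum of $\Phi$ over its descendants of level $i$. Then
$$S_0=\Phi(\Lambda),\qquad S_1=aS_0-\Phi(\mathfrak p\Lambda),\qquad S_{i+1}=aS_i-p^{1-w}S_{i-1}\quad(i\ge1).$$

Some prime $\ell\ne p$ divides $a_p$, since $a_p$ is even for odd $p$ and $a_2=-24$. Hence
$$S_r=\alpha\Phi(\Lambda)+\beta\Phi(\mathfrak p\Lambda),$$
where $\alpha,\beta\in\mathbb Z[1/p]$ and exactly one of them is divisible by $\ell$. By hypothesis, $S_r$ vanishes for both $\Lambda$ and $\mathfrak p\Lambda$. These two linear equations in $\Phi(\Lambda),\Phi(\mathfrak p\Lambda)$ have determinant $\alpha^2-p^{-w}\beta^2$, which is non-zero modulo $\ell$. So $\Phi(\Lambda)=0$. ∎

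Now suppose that $F_n$ vanishes on $D$. Lemma 5.1 and Proposition 4.1 leave only
$$d\in\{-3,-4,-8,-24\}\ \text{ for }\eta,\eta^3,\qquad d\in\{-3,-4,-39,-52\}\ \text{ for }\Delta.$$
The conductor is still arbitrary.

### 5.3. The field $d=-8$

The prime $3$ splits, so Lemma 3.3(b) applies.

Let $f=\eta^3$. The ideal $(3,B_4)$ of $\mathbb Z_{(3)}[P,B_4,B_6]$ is $\partial$-stable and contains $\partial P$. Hence $F_n\equiv(P/8)^n\not\equiv0\pmod{\mathfrak m}$.

Let $f=\eta$. The polynomial $24^nF_n=V_{2n}$ lies in $\mathbb Z[P,Q,R]$. The constant term of Ramanujan's series gives $V_{2n}(1,1,1)=1$. Since $Q\equiv P^2$ and $R\equiv P^3$, we get $V_{2n}\equiv P^n\not\equiv0\pmod{\mathfrak m}$.

### 5.4. The other five fields

For $d=-4,-24,-39$ use the split prime $p=5$. Scale so that $Q=1$, and put $x=R$. Then $\mathcal P\equiv x$.

For $d=-3,-52$ use the split prime $p=7$. Scale so that $R=1$, and put $x=Q$. Then $\mathcal P\equiv x^2$.

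Let $\mathcal G_n(x)=12^nF_n(\mathcal P,Q,R)$. On each residue disc of good reduction, this is a power series with integral coefficients. It reduces to a polynomial $g_n\in\mathbb F_p[x]$. The ideals $(5,Q-1,P-R)$ and $(7,R-1,P-Q^2)$ are $\partial$-stable. Hence $g_0=1$ and
$$g_{n+1}=kxg_n+(x^2-1)g_n'\quad(p=5),\qquad g_{n+1}=kx^2g_n+4(x^3-1)g_n'\quad(p=7).$$
Up to non-zero constants, the sequence $g_1,g_2,\dots$ repeats the following blocks.

| $f$ | $p=5$ | $p=7$ |
|---|---|---|
| $\Delta$ | $x,\ \ x^2+3,\ \ x(x^2+1),\ \ 1$ | $x^2,\ \ x(x^3+1),\ \ 1$ |
| $\eta$ | $x,\ \ x^2+1$ | $x^2,\ \ x(x^3-3),\ \ x^6+5x^3+2$ |
| $\eta^3$ | $x,\ \ 1$ | $x^2,\ \ x(x^3+1),\ \ 1$ |

By Weierstrass preparation, the number of zeros of $\mathcal G_n$ in a residue disc is the multiplicity of the corresponding root of $g_n$.

Homogeneity gives $\mathcal G_n(-x)=(-1)^n\mathcal G_n(x)$ for $p=5$, and $\mathcal G_n(\rho x)=\rho^{2n}\mathcal G_n(x)$ for $p=7$. The zero that this forces at $x=0$ accounts for the full multiplicity in the table. So the disc $v(x)>0$ gives only cases (a) and (b).

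Assume from now on that $x$ is a unit.

**The sextic.** Here $f=\eta$ and $d=-3$. The residue of $x^3$ is $\xi=1+i\in\mathbb F_{49}$, for a choice of $i$ with $i^2=-1$. Over $\overline{\mathbb F}_7$, the reduction of $E$ is isomorphic to
$$Y^2=X^3+\xi X+5\xi.$$
This curve has Hasse invariant $\xi$, so its trace over $\mathbb F_{49}$ satisfies $t\equiv\xi^8=2\pmod7$. Since $d=-3$, the number $196-t^2$ is three times a square. This forces $t=2$. The curve then has a rational point of order $2$, so the cubic has a root in $\mathbb F_{49}$.

The Cardano resolvent of the cubic is $T^2+5\xi T+\xi^3$, with roots $5+i$ and $-3+i$. As $\mathbb F_{49}$ contains the cube roots of unity, the cubic has a root there only if $5+i$ is a cube. But the norm of $5+i$ is $5$, which is not a cube in $\mathbb F_7$. So the sextic does not occur.

**The other entries.** In each of them the non-zero roots are simple and form at most one orbit under $x\mapsto-x$, or under $x\mapsto\rho x$. The corresponding zeros of $\mathcal G_n$ therefore give at most one value of $j$. By Lemma 3.1, $h(D)=1$. Hence $D\in\{-16,-12,-27\}$.

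For $D=-16$ we have $j=66^3\equiv1\pmod5$. The non-zero roots in the table give $j=1728/(1-x^2)\equiv2$ or $4$. So $D\ne-16$.

For $D=-12$ and $D=-27$, the classical values of $(j,PQ/R)$ are $(54000,\frac5{11})$ and $(-12288000,\frac{160}{253})$; see [CG]. Up to scaling,
$$(P,Q,R)=(1,5,11)\quad\text{and}\quad(4,40,253).$$
So $Q^3/R^2\equiv3$ and $-1\pmod 7$, respectively. By the table, $n\equiv2\pmod3$, and apart from (c) only two cases remain.

**The case $f=\eta$, $D=-12$.** The operator $24\partial$ maps $\mathbb Z[P,Q,R]$ into $2\mathbb Z[P,Q,R]$. Hence $V_{2n}\equiv P^n\pmod2$, and $V_{2n}(1,5,11)$ is odd.

**The case $f=\Delta$, $D=-27$.** Put $Z=6B_6=\partial^2P$. By (2.3), the ring $\mathbb Z_{(3)}[P,B_4,Z]$ is $\partial$-stable. Our point is
$$(P,B_4,Z)=(4,-1,\tfrac54)\equiv(1,-1,-1)\pmod3.$$

Work modulo the $\partial$-stable ideal $(3,P^3-1)$. Then $\partial Z=PZ$, so $\partial^nZ=F_nZ$. Also $F_2=P^2+2B_4$ and $F_3=1+Z$. Put $z=Z+1$. In characteristic $3$ the operator $\partial^3$ is a derivation, so
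$$\partial^3z=z^2-z,\qquad\partial^6z=z-z^3,\qquad\partial^7z=\partial z.$$
Thus $\partial^nz$ has period $6$ for $n\ge1$.

At our point, $z=0$, $\partial z=-1$ and $\partial^2z=1$. Therefore
$$\partial^5z=2(\partial z)^2+(2z-1)\partial^2z=1.$$
Hence $F_n\equiv-1\pmod3$ whenever $n\equiv2\pmod3$. (The first two such values are $F_2=14$ and $F_5=140$.) This proves Theorem 1. ∎

## 6. Proof of Theorem 2

We prove the theorem for every $f=\eta^{2k}\varphi$, where $k=k_1/k_2$ with $k_1,k_2$ positive integers, and $\varphi\ne0$ is meromorphic on the upper half-plane and algebraic over $\mathbb Q(j)$.

This covers the forms in Theorem 2 that have algebraic Fourier coefficients, and these span the space of all such forms. A general form is $\sum c_if_i$, where the $f_i\ne0$ have algebraic coefficients and the $c_i$ are linearly independent over $\overline{\mathbb Q}$. For large $|D|$, the formulas below show that the numbers $\partial^nf_i(\tau)$ are algebraic multiples of one common number. So $\partial^nf(\tau)=0$ implies $\partial^nf_1(\tau)=0$, and the general case follows.

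Implied constants may depend on $f$ and $\varepsilon$, but not on $n$, $p$ or $D$. A prime is *large* if it exceeds a suitable constant depending on $f$.

Let $\Xi(j,T)$ be the monic minimal polynomial of $\varphi$ over $\mathbb Q(j)$, of degree $\mu$. Choose $0\ne G\in\mathbb Z[j]$, divisible by $6k_1k_2\,j(j-1728)$, such that $\Xi$ has coefficients in $A_0=\mathbb Z[j,1/G]$ and its discriminant and constant term are units of $A_0$. Then $A=A_0[\varphi]$ is stable under $d/dj$, and $\varphi\in A^\times$.

Put $W=R/Q$ and $J=j/(j-1728)$. Then
$$Q=JW^2,\qquad R=JW^3,\qquad\partial j=-jW,\qquad\partial W=\frac{PW}6+\Big(\frac13-\frac J2\Big)W^2.$$
So §2 applies with $u=-jW\varphi^{-1}d\varphi/dj$, and $F_n\in A[P,W]$ is homogeneous of degree $n$ in $P,W$. Let $\mathcal N_n(j,X)\in A_0[X]$ be the norm of $F_n|_{P=X,\,W=1}$.

Suppose that $\partial^nf(\tau)=0$, where $|D|$ is large. Then $G(j(\tau))\ne0$, so $f(\tau)$ is finite and non-zero, and $n\ge1$. By Lemma 3.1,
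$$\mathcal N_n(j,P/W)=0\quad\text{at every CM point of discriminant }D.\tag{6.1}$$
We shall contradict Siegel's bound $h(D)\gg|D|^{1/2-\varepsilon}$.

### Step 1. Every prime $p\,\|\,D$ satisfies $p\ll|D|^\varepsilon$

We may assume that $p$ is large. Then
$$v((k)_m)\le v((k_1+mk_2)!)\le\frac{k_1+mk_2}{p-1}<\frac m2\qquad(m\ge1).$$

Suppose that $G(j)$ is a $v$-unit at some CM point of discriminant $D$. Then $W$ is a unit, and every root of $\Xi(j,T)$ is integral. Substituting any of these roots for $\varphi$ makes all $F_m(0)$ integral, so (4.1) holds. Every factor of the norm in (6.1) is then non-zero, a contradiction.

So all $h(D)$ singular moduli reduce to roots of $G$ modulo $p$. The corresponding curves therefore reduce to $O(1)$ supersingular curves.

Normalize the action of $\mathcal O$ on each curve $E$ by its action on $\omega$. The reduction $\bar E$, together with the embedding $\mathcal O\to\operatorname{End}\bar E$, determines $E$. To see this, consider
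$$\operatorname{Hom}(E,E')\to\operatorname{Hom}_{\mathcal O}(\bar E,\bar E').$$
This is a degree-preserving injection of lattices of rank $2$. It is surjective away from $p$, since reduction is injective on torsion of order prime to $p$. It is surjective at $p$, since $E,E'$ admit an isogeny of degree prime to $p$ and $\mathcal O$ is maximal at $p$. Hence isomorphisms lift.

It remains to count elements of trace $0$ and norm $|D|$ in $\operatorname{End}\bar E$. This is a maximal order of reduced discriminant $p$. On its trace zero lattice, the norm is an integral positive ternary form of determinant $\asymp p^2$.

Choose a Minkowski reduced basis. Its last vector has norm $\gg p^{2/3}$. Since $p\le|D|$, the last coordinate of a vector of norm $|D|$ takes $O(|D|^{1/2}p^{-1/3})$ values. For each value, completing squares gives an equation $x_1^2+m_1x_2^2=m_2$ with $m_1\ge1$ and $m_2\ll|D|^{O(1)}$. By the divisor bound it has $O(|D|^\varepsilon)$ solutions. Thus
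$$h(D)\ll|D|^{1/2+\varepsilon}p^{-1/3},$$
and Siegel's bound proves the claim.

### Step 2. If a large prime $p\nmid D$ splits in $K$, then $h(D)\ll p^2$

Modulo $p$, write $E_{p+1}/(E_{p-1}W)=\sigma(j)$. The function $\sigma\in\mathbb F_p(j)$ has degree $O(p)$. The forms $E_{p-1}$ and $E_{p+1}$ are coprime modulo $p$ [SD], so $\sigma$ has a pole at every supersingular $j\ne0,1728$. Put
$$H_n(j)=\mathcal N_n(j,\sigma(j))\in\mathbb F_p(j).$$

By Deuring's theorem [La, Ch. 13], the $h(D)$ singular moduli have distinct ordinary reductions. By (6.1) and Lemma 3.3, each reduction that is not a root of $G$ is a zero of $H_n$. We bound the number of such zeros.

Map $A_0[P,W]$ to $\mathbb F_p((q))$ by $q$-expansion, sending $P$ to $E_2$. This map takes $\partial$ to $\mathcal D$ and $P/W$ to $\sigma(j)$. The derivation $\mathcal D$ extends uniquely to the separable closure of $\mathbb F_p((q))$. By uniqueness, the identity of derivations $\mathcal D^p=\mathcal D$ persists there.

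For each root $\bar\varphi$ of $\Xi$, the element $\bar f=\Delta^{k/12}\bar\varphi$ lies in this closure. By (2.1),
$$W^{\mu n}H_n(j)=\prod_{\bar\varphi}\frac{\mathcal D^n\bar f}{\bar f}.$$
Choose $n'\equiv n\pmod{p-1}$ with $1\le n'\le p-1$. Then $H_n$ is $H_{n'}$ times a power of $W^{1-p}=E_{p-1}^2/W^{p-1}$. This last rational function of $j$ has no zero or pole at any ordinary $j\ne0,1728$. So it suffices to count the zeros of $H_{n'}$.

Suppose that $H_{n'}$ is identically zero. Then $\mathcal D^{n'}\bar f=0$ for some $\bar f$. Hence $\mathcal D\bar f=\mathcal D^p\bar f=0$, and $H_1=0$. The leading coefficient of $\mathcal N_1$ in $X$ is the unit $(k/12)^\mu$, so $\sigma$ is integral over $\mathbb F_p[j,1/G]$. All finite poles of $\sigma$ are then roots of $G$. This is false for large $p$, as there are $p/12+O(1)$ supersingular values.

Finally, induction in (2.1) gives a constant $C$ with the following property. The coefficient of each $\varphi^iP^aW^{m-a}$ in $G^{Cm}F_m$, for $0\le i<\mu$, is a polynomial in $j$ of degree $O(m)$. Therefore $\deg H_{n'}\ll pn'\ll p^2$, which proves the claim.

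### Step 3. There is a small split prime

Let $\chi=\left(\frac d\cdot\right)$ and $S(t)=\sum_{m\le t}\chi(m)$. We use two known estimates.

- Burgess [Bu]: for each $\varepsilon>0$ there is $\gamma>0$ with $S(t)\ll t^{1-\gamma}$ for $t\ge|d|^{1/4+\varepsilon}$.
- Graham and Ringrose [GR, Theorem 5]: there are $\delta_0,\gamma>0$ such that $S(t)\ll t^{1-\gamma}$ for $t\ge|d|^{1/5}$, provided all prime factors of $d$ are at most $|d|^{\delta_0}$.

Put $\delta=\min(\delta_0/2,1/4)$. If $c\ge|D|^\delta$, then $|d|\le|D|^{1-2\delta}$, and we apply the first estimate with $\varepsilon=\delta/4$.

If $c<|D|^\delta$, then $|d|\ge|D|^{1/2}$. Each odd prime factor of $d$ either divides $c$ or exactly divides $D$. By Step 1, all prime factors of $d$ are at most $|D|^\delta\le|d|^{\delta_0}$ for large $|D|$, and we apply the second estimate.

In both cases there are fixed $0<\alpha<\frac14$ and $0<\gamma<1$ with
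$$S(t)\ll|D|^\alpha+t^{1-\gamma}\qquad(t\ge1).$$

We now follow the classical argument of Linnik and Vinogradov for the least split prime. Let $M_0$ be the product of the primes that are not large. Let $\chi'$ equal $\chi$ on integers prime to $M_0D$, and $0$ elsewhere. By Möbius inversion, the partial sums of $\chi'$ satisfy the same bound with an extra factor $|D|^\varepsilon$. By Siegel's theorem, $L(1,\chi')\gg|D|^{-\varepsilon}$.

Fix $\alpha<\alpha'<\beta<\frac14$, and put $Y=|D|^{\alpha'}$ and $X=|D|^\beta$. The hyperbola method, cutting the variable of $\chi'$ at $Y$, gives
$$\sum_{m\le X}(1*\chi')(m)=XL(1,\chi')+O\Big(Y+X|D|^\varepsilon\big(|D|^\alpha Y^{-1}+Y^{-\gamma}\big)\Big)\gg X|D|^{-\varepsilon}$$
for sufficiently small $\varepsilon$.

If no prime $p\le X$ had $\chi'(p)=1$, then each summand would be $0$ or $1$. It would be non-zero only if $m$ is a square times a divisor of $M_0D$. The sum would then be $O(X^{1/2}|D|^\varepsilon)$, which is impossible.

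So some large split prime $p\nmid D$ satisfies $p\le|D|^\beta$. Step 2 gives $h(D)\ll|D|^{2\beta}$ with $2\beta<\frac12$. This contradicts Siegel's bound and proves Theorem 2. ∎

## 7. Central values

### Proof of Theorem 3

Put $m=k-1$ and $t=\lfloor m/2\rfloor$. Let $\mathcal Q=[a,b,c]$ run through representatives of the classes of positive binary forms of discriminant $-N$. Put $\tau_{\mathcal Q}=(b+\sqrt{-N})/(2a)$ and $y_{\mathcal Q}=\operatorname{Im}\tau_{\mathcal Q}$. Let $g_{\mathcal Q}$ be the form attached to $\Theta_{a,c}$ in Lemma 2.2.

The product $ac$ is odd exactly when $N\equiv3\pmod8$. So the root number is $+1$ exactly when $m\equiv ac\pmod2$. Under this condition we claim that
$$\frac1h\sum_{\psi\in\Psi_k}L(\psi,k)=\frac{4^t\pi}{m!\sqrt N}\sum_{\mathcal Q}\sqrt{2y_{\mathcal Q}}\,(4\pi y_{\mathcal Q})^m\,\big|\partial^tg_{\mathcal Q}(\tau_{\mathcal Q})\big|^2.\tag{7.1}$$
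This is an averaged form of the factorization of Rodriguez Villegas and Zagier [RZ]. We give a proof that covers composite $N$.

**Reduction to binary theta series.** Let $\chi=\left(\frac{-N}\cdot\right)$ and
$$\mathcal Z(s)=\frac1h\sum_\psi L(\psi,s)=\frac12\sum_{\alpha\ne0}\epsilon(\alpha)\alpha^{2m+1}|\alpha|^{-2s},$$
where $\alpha$ runs through the ring of integers. Consider the Eisenstein series
$$\mathcal E(\tau,s)=\frac12\sum_{(u,v)\ne(0,0)}\frac{\chi(v)}{uN\tau+v}\,\frac{y^s}{|uN\tau+v|^{2s}}.$$
Put $\tau_0=\frac12+iy_0$, where $y_0=1/(2\sqrt N)$. Then $\alpha=uN\tau_0+v$ runs through the ring of integers, and $\epsilon(\alpha)=\chi(v)$.

In weight $w$ we have $\partial y^s=-(s+w)y^{s-1}/(4\pi)$, and $\partial$ commutes with the slash action. Hence
$$\partial^m\mathcal E(\tau_0,s)=(-4\pi)^{-m}(s+1)_m\,y_0^{s-m}\,\mathcal Z(s+k).$$
Continue this identity to $s=0$. Hecke's formula there reads
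$$\mathcal E(\tau,0)=\frac\pi{\sqrt N}\sum_{\mathcal Q}\sum_{u,v\in\mathbb Z}q^{\mathcal Q(u,v)}.$$

By (2.2) in weight $1$,
$$\partial^mq^r=m!\,(-4\pi y)^{-m}L_m(4\pi ry)\,q^r,\qquad L_m(x)=\sum_{i=0}^m\binom mi\frac{(-x)^i}{i!}.$$
Therefore $\mathcal Z(k)=\frac\pi{\sqrt N}\sum_{\mathcal Q}T_{\mathcal Q}$, where
$$T_{\mathcal Q}=\sum_{\lambda\in\Lambda}\kappa(\lambda)\,L_m(\nu|\lambda|^2)\,e^{-\nu|\lambda|^2/2}.$$
Here $\Lambda=\mathbb Z+\mathbb Z\tau_{\mathcal Q}$, $\nu=\pi/y_{\mathcal Q}$, and $\kappa(u+v\tau_{\mathcal Q})=(-1)^{au+uv+cv}$.

**Factorization.** Define
$$\mathcal K(z,w)=e^{\nu zw}\sum_{\lambda\in\Lambda}\kappa(\lambda)\,e^{\nu(z\bar\lambda-\lambda w-|\lambda|^2/2)}.$$
Its coefficient of $z^mw^m$ is $\nu^mT_{\mathcal Q}/m!$. Shifting the summation variable gives
$$\mathcal K(z+\lambda,w)=\kappa(\lambda)\,e^{\nu(z\bar\lambda+|\lambda|^2/2)}\,\mathcal K(z,w)\qquad(\lambda\in\Lambda).$$
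The entire functions of $z$ with this transformation law form a one-dimensional space, spanned by $\Theta(z)=\Theta_{a,c}(z;\tau_{\mathcal Q})$.

Let $dA$ be Lebesgue measure. Unfolding gives
$$\int_{\mathbb C/\Lambda}\mathcal K(z,w)\overline{\Theta(z)}e^{-\nu|z|^2}dA=\int_{\mathbb C}e^{\nu zw}\,\overline{\Theta(z)}e^{-\nu|z|^2}dA=y_{\mathcal Q}\,\overline{\Theta(\bar w)}$$
and
$$\int_{\mathbb C/\Lambda}|\Theta(z)|^2e^{-\nu|z|^2}dA=\int_{\mathbb R}e^{-2\nu r^2}dr=\sqrt{y_{\mathcal Q}/2}.$$
Thus $\mathcal K(z,w)=\sqrt{2y_{\mathcal Q}}\,\Theta(z)\overline{\Theta(\bar w)}$. Comparing coefficients of $z^mw^m$ by Lemma 2.2 proves (7.1).

**Conclusion.** Since $N>3$ is odd and squarefree, some prime $p\ge5$ exactly divides it. By Proposition 4.1, every term on the right of (7.1) is positive. In particular, some $L(\psi,k)$ is non-zero.

By Shimura's theorem [Sh], non-vanishing of $L(\psi,k)$ is preserved by Galois conjugation. Every $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q(\sqrt{-N}))$-orbit in $\Psi_k$ has at least $h/\#\mathrm{Cl}[2k-1]$ elements [Ro, KMY]. This proves Theorem 3. ∎

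### Proof of Corollary 4

Choose a Heegner point for $\mathcal O_K$ on $X_0(M)$. Restrict the automorphic form attached to $\partial^{m-k/2}f$ to the corresponding orbit of $\mathbb A_K^\times$. The restriction is a finite linear combination of unramified characters of the stated infinity type, up to complex conjugation.

By Theorem 2, or by Theorem 1 for $\Delta$, the restriction is non-zero for every $m\ge k/2$. So some toric period is non-zero. By Waldspurger's theorem [Wa], a non-zero toric period implies that the corresponding central value is non-zero. ∎

## References

[AOS] T. Amdeberhan, K. Ono, A. Singh, *Derivatives of theta functions as traces of partition Eisenstein series*, Nagoya Math. J. (2025).

[BD] G. Boxer, P. Diao, *Effective nonvanishing of canonical Hecke L-functions*, Proc. Amer. Math. Soc. 138 (2010), 3891–3897.

[BT] A. Burungale, Y. Tian, *Horizontal non-vanishing of Heegner points and toric periods*, arXiv:1712.01465.

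[Bu] D. A. Burgess, *On character sums and L-series II*, Proc. London Math. Soc. 13 (1963).

[CG] I. Chen, G. Glebov, *On Chudnovsky–Ramanujan type formulae*, arXiv:1609.05778.

[GMR] P. Guerzhoy, M. Mertens, L. Rolen, *Periodicities for Taylor coefficients of half-integral weight modular forms*, arXiv:1904.09040.

[GR] S. W. Graham, C. J. Ringrose, *Lower bounds for least quadratic non-residues*, in Analytic Number Theory, Progr. Math. 85 (1990).

[Gr] R. Greenberg, *On the critical values of Hecke L-functions for imaginary quadratic fields*, Invent. Math. 79 (1985).

[K1] N. Katz, *p-adic properties of modular schemes and modular forms*, Lecture Notes in Math. 350 (1973).

[K2] N. Katz, *p-adic interpolation of real analytic Eisenstein series*, Ann. of Math. 104 (1976).

[KMY] B. D. Kim, R. Masri, T. Yang, *Nonvanishing of Hecke L-functions and the Bloch–Kato conjecture*, Math. Ann. 349 (2011).

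[La] S. Lang, *Elliptic Functions*, 2nd ed., Springer, 1987.

[LS] H. Larson, G. Smith, *Congruence properties of Taylor coefficients of modular forms*, arXiv:1406.2999.

[LY] L. Yang, *Fourier spectral reciprocity and canonical Hecke L-functions*, arXiv:2608.23886.

[MR] H. Montgomery, D. Rohrlich, *On the L-functions of canonical Hecke characters of imaginary quadratic fields II*, Duke Math. J. 49 (1982).

[OR] C. O'Sullivan, M. Risager, *Non-vanishing of Taylor coefficients and Poincaré series*, arXiv:1008.5092.

[Ro] D. Rohrlich, *Galois conjugacy of unramified twists of Hecke characters*, Duke Math. J. 47 (1980).

[RZ] F. Rodriguez Villegas, D. Zagier, *Square roots of central values of Hecke L-series*, in Advances in Number Theory, Oxford, 1993.

[SD] H. P. F. Swinnerton-Dyer, *On ℓ-adic representations and congruences for coefficients of modular forms*, Lecture Notes in Math. 350 (1973).

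[Sh] G. Shimura, *On the periods of modular forms*, Math. Ann. 229 (1977).

[Wa] J.-L. Waldspurger, *Sur les valeurs de certaines fonctions L automorphes en leur centre de symétrie*, Compositio Math. 54 (1985).

[Y] T. Yang, *Nonvanishing of central Hecke L-values and rank of certain elliptic curves*, Compositio Math. 117 (1999).

[Z] D. Zagier, *Elliptic modular forms and their applications*, in The 1-2-3 of Modular Forms, Springer, 2008.
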